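\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\Cl}{\mathrm{Cl}}

\begin{document}

\title[Fried pants compute Floer homology]{Fried pants compute the Floer homology of pseudo-Anosov flow complements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\phi$ be a pseudo-Anosov flow with no perfect fits relative to a collection of closed orbits, and let $Y^\sharp$ be their exterior, sutured along the degeneracy curves. Alfieri and Tsang proved that every multi-orbit which cannot be resolved along a Fried pants contributes one dimension to $SFH(Y^\sharp)$. We remove the irreducibility hypothesis and compute the whole group. It is the homology of the complex generated by simple multi-orbits whose differential counts embedded Fried pants, each exactly once. Adding one explicit linear term for each suture gives the full link Floer complex over the power series ring. For suspension flows this expresses every grading of $SFH(Y^\sharp)$ in terms of periodic points.
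\end{abstract}

\maketitle

\section{Introduction}

Let $\phi$ be a pseudo-Anosov flow on a closed oriented 3-manifold $Y$. Let $\cC$ be a nonempty finite collection of closed orbits, containing the singular ones, relative to which $\phi$ has no perfect fits. Blowing up $\cC$ gives a flow $\phi^\sharp$ on $Y^\sharp=Y\setminus\nu(\cC)$. Its closed orbits in $\partial Y^\sharp$, the \emph{boundary orbits}, make $Y^\sharp$ a sutured manifold. They cut $\partial Y^\sharp$ into annuli, which we call \emph{quadrants}. The quadrants are alternately \emph{red} and \emph{blue} (Section \ref{sec:orbitspace}).

Alfieri and Tsang \cite{AT25a} built a complex for the sutured Floer homology $SFH(Y^\sharp)$ whose generators determine multi-orbits of $\phi^\sharp$. The main theorem of \cite{AT25b} says that a pants-irreducible, or more generally sleek, multi-orbit gives a summand of that complex with one-dimensional homology. These are summands in which no resolution along a Fried pants occurs. The purpose of this paper is to compute the contribution of the pants, and so all of $SFH(Y^\sharp)$.

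\subsection{The pants complex}

A multi-orbit is \emph{simple} if it is a finite set of distinct primitive closed orbits. A surface is \emph{carried} by a veering triangulation if it is glued from copies of the faces, compatibly with their coorientations. Two carried surfaces are regarded as equal if they use each face equally often.

\begin{defn}\label{def:pants}
Let $\gamma,\gamma'$ be simple multi-orbits in the interior of $Y^\sharp$. An \emph{embedded Fried pants from $\gamma$ to $\gamma'$} is a thrice-punctured sphere carried by the veering triangulation of $Y\setminus(\cC\cup\gamma\cup\gamma')$ such that:
\begin{enumerate}
\item it has one end on each orbit of $\gamma\setminus\gamma'$, running once against the flow, and one end on each orbit of $\gamma'\setminus\gamma$, running once with the flow;
\item its other ends lie on $\partial Y^\sharp$ and are parallel to the boundary orbits.
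\end{enumerate}
\end{defn}

Such a surface can be made embedded and positively transverse to the flow \cite{LMT23}. An end on $\partial Y^\sharp$ lies in a quadrant, and can be pushed onto either of the two adjacent boundary orbits. For simple multi-orbits $a,a'$ of $\phi^\sharp$, let $n(a,a')$ be the number of ways to choose an embedded Fried pants from the interior part of $a$ to that of $a'$, and to push its ends in this way, so that its oriented boundary becomes $a'-a$. Define
\[
PC(\phi,\cC)=\bigoplus_{a\text{ simple}}\F\cdot a,\qquad \partial a=\sum_{a'}n(a,a')\,a' .
\]

\begin{thm}\label{thm:main}
The sum defining $\partial a$ is finite, $\partial^2=0$, and
\[H_*(PC(\phi,\cC))\cong SFH(Y^\sharp).\]
The isomorphism takes the grading by $[a]\in H_1(Y^\sharp)$ to the relative $\mathrm{spin}^c$ grading.
\end{thm}

No orientability of the invariant foliations is assumed.

\begin{eg}[Figure-eight knot]
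Suspend $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ and let $\cC$ be the orbit of the origin. Period zero has one generator, the empty set. Period one has the four boundary orbits. Period two has six pairs of boundary orbits and two interior orbits. Each interior orbit bounds one pants, whose other ends lie in the two red quadrants in one case and in the two blue quadrants in the other. The homology in these periods has dimensions $1,4,4$. Compare the example in \cite[Section 1.1]{AT25b}.
\end{eg}

\subsection{Relation with pants-irreducible multi-orbits}

Consider the equivalence relation on simple multi-orbits generated by $n(a,a')\neq0$.

\begin{cor}\label{cor:split}
The group $SFH(Y^\sharp)$ is the direct sum, over the equivalence classes, of the homologies of the subcomplexes they span. In particular, $\dim SFH(Y^\sharp)$ is at least the number of simple multi-orbits that are alone in their class.
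\end{cor}

A pants-irreducible multi-orbit in the sense of \cite{AT25b} cannot be resolved even along an immersed pants, so it is alone in its class. We therefore recover its one-dimensional contribution, and the resulting lower bound of \cite{AT25b}, as the case of a one-element class. We use different Heegaard diagrams from Alfieri and Tsang, and we do not identify the two decompositions at chain level.

\subsection{The full link Floer complex}

Fill $Y^\sharp$ along the degeneracy slopes. The cores form a link with one basepoint for each suture. Let $CFL(\phi,\cC)$ be its curved link Floer complex over the ring of power series with one variable for each basepoint.

For a quadrant $Q$ with boundary orbits $\pi,\pi'$, define two operators on $PC(\phi,\cC)$. The operator $\iota_Q$ is the sum of deleting $\pi$ and deleting $\pi'$, and $\lambda_Q$ is the sum of adding $\pi$ and adding $\pi'$. Deleting an absent orbit, or adding one already present, gives zero.

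\begin{thm}\label{thm:cfl}
After matching quadrants with basepoints in cyclic order, $CFL(\phi,\cC)$ is homotopy equivalent to $PC(\phi,\cC)[[U_Q]]$ with the differential
\[\partial+\sum_{Q\text{ blue}}U_Q\,\iota_Q+\sum_{Q\text{ red}}U_Q\,\lambda_Q .\]
\end{thm}

\subsection{Applications to suspension flows}

Suppose $\phi^\sharp$ is the suspension of a blown-up pseudo-Anosov map $f^\sharp$. Let $P$ be the least period of $f^\sharp$, and let $e$ be the total number of prongs at the punctures. The fiber splits $SFH(Y^\sharp)$ into groups $SFH(Y^\sharp,n)$ with $0\le n\le 3e/2$ \cite{AT25a}. These are computed in \cite{AT25b} for $n<2P$ and in the symmetric range. The case $n=1$ is parallel to the fixed point theorems of Ni \cite{Ni22} and Ghiggini--Spano \cite{GS22}.

\begin{cor}\label{cor:susp}
For every $n$, the group $SFH(Y^\sharp,n)$ is the homology of the finite complex generated by the $f^\sharp$-invariant sets of $n$ points, with differential counting embedded Fried pants. Consequently, every primitive interior orbit of period greater than $3e/2$ cobounds an embedded Fried pants with two distinct shorter orbits.
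\end{cor}

\subsection{Relation with Zung's chain complex}

Transverse pants were introduced by Fried \cite{Fri83}. The idea of counting embedded ones to define a differential on multi-orbits is due to Zung, who constructs such a complex for Anosov flows over a Novikov ring. Our source for his work is \cite[Section 1.5]{AT25b}. The conjecture of Zung recorded there asks for a larger complex with two spectral sequences, one giving sutured Floer homology and the other starting from the pants complex.

Theorem \ref{thm:main} establishes the comparison that this conjecture is meant to supply, for the blown-up flow and without Novikov weights. The comparison is an isomorphism, so no transverse surfaces other than pants are needed. We do not construct the larger complex itself.

\subsection{Outline of the proof}

A Markov partition gives a Heegaard diagram whose states are simple multi-orbits (Section \ref{sec:markov}). For a fine partition, effective domains become carried surfaces, and an analogue of Hutchings' ECH index formula \cite{Hut14} shows that those of index one are pants (Section \ref{sec:positive}). There are also annuli of index zero in $\partial Y^\sharp$. We eliminate their effect by using the basepoint actions to choose a basis.

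The main step is to count holomorphic disks in the class of a pants (Section \ref{sec:count}). When enough of its ends lie on $\partial Y^\sharp$, the pants fits in a single rectangle of another Markov partition. Its two multi-orbits are then the only generators of a vanishing Floer group, so they cancel. We reduce the general case to this one by drilling out orbits and refilling them with contact handles. Section \ref{sec:proofs} passes to the limit over finer partitions.

\medskip\noindent\textbf{Notational conventions.} We write $\F=\Z/2$ and $M=Y^\sharp$. We isotope the sutures to the cores of the quadrants, and use the same letter for a quadrant and its suture.

\section{Background material}

\subsection{The orbit space}\label{sec:orbitspace}

Let $\cO$ be the orbit space of the lift of $\phi$ to $\widetilde Y$. We draw it with the flow pointing at the viewer and the stable leaves vertical. Lifts of orbits of $\cC$ are \emph{cusps}, and the half-leaves issuing from them are \emph{prongs}. Modulo $\pi_1(Y)$, prongs correspond to boundary orbits, and the sectors between consecutive prongs correspond to quadrants. Northeast and southwest quadrants are red, and the others are blue. Put $\epsilon_Q=1$ for red $Q$ and $\epsilon_Q=-1$ for blue $Q$. On a quadrant, $\phi^\sharp$ runs from the orbit of the vertical prong to that of the horizontal one.

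Our hypothesis makes $\phi$ transitive \cite[Section 2.1]{AT25a}, so the prongs of each kind are dense. We may also assume that $\phi$ is a smooth pseudo-Anosov flow, by \cite{Sha21} and \cite[Theorem 5.11]{AgT24}.

For overlapping rectangles, $R\prec R'$ means that $R'$ is taller and thinner than $R$. An element of $\pi_1(Y)$ fixing a point of $\cO$ is \emph{forward} if it translates that orbit in the direction of the flow. It then contracts the horizontal leaf through the point and expands the vertical one.

\subsection{Veering triangulations}\label{sec:veering}

We use the following facts from \cite[Sections 4 and 5]{LMT23}; see \cite[Chapter 2]{Tsa23} for drilled regular orbits. Let $\cC'\supset\cC$ be a finite set of closed orbits. The simplices of the veering triangulation of $Y\setminus\cC'$ correspond to rectangles with no lift of $\cC'$ in their interior, modulo the free action of $\pi_1(Y)$.
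\begin{itemize}
\item An edge has its vertices at opposite corners. It has the color of those corners.
\item A face has one vertex at a corner, which we call \emph{flat}, and one on each side away from that corner. A vertical half-leaf enters the rectangle at one of the latter, and a horizontal half-leaf at the other.
\item A tetrahedron has one vertex on each side.
\end{itemize}
The face rectangles cover $\cO$, and each is the union of its three edge rectangles. If a face lies above the tetrahedron $t$ and below $t'$, then $R_t\prec R_{t'}$ and its rectangle is $R_t\cap R_{t'}$.

The faces whose flat vertex occupies a given quadrant at $p$ form a \emph{staircase} $pv_iv_{i+1}$, $i\in\Z$. In a northeast quadrant we index it so that $v_{i+1}$ is below and to the right of $v_i$. The tetrahedra and faces that a given half-leaf enters from its vertex form a directed cycle of the dual graph, parallel to the corresponding boundary orbit.

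Finally, the faces can be made positively transverse to $\phi$, each lying over the interior of its rectangle.

\subsection{Heegaard Floer homology}\label{sec:HF}

We follow \cite{Juh06}. We cap off the boundary of the Heegaard surface, so that a domain has a multiplicity $n_Q$ at each suture $Q$. A domain $D$ from $x$ to $y$ has index $\mu(D)=e(D)+n_x(D)+n_y(D)$ \cite{Lip06}. Only effective domains have holomorphic representatives, and an empty embedded polygon counts once; see \cite[Section 2]{AT25b}.

Let $\partial_n$ count the index one disks with multiplicities $n=(n_Q)$. The sutured differential is $\partial_0$, and the link Floer differential is $\sum U^n\partial_n$. By \cite[Section 2]{Zem17},
\begin{equation}\label{eq:curv}
\Big(\sum U^n\partial_n\Big)^2=\sum_\pi U_QU_{Q'},
\end{equation}
where $\pi$ runs over the boundary orbits and $Q,Q'$ are the quadrants adjacent to $\pi$.

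Let $\Phi_Q$ be the coefficient of $U_Q$ in this differential. These are the basepoint actions studied in \cite{BLS17,Zem17}. On homology they represent the Clifford algebra $\Cl$ with relations
\[\Phi_Q^2=0,\qquad \Phi_Q\Phi_{Q'}+\Phi_{Q'}\Phi_Q=\#\{\text{boundary orbits adjacent to both }Q\text{ and }Q'\}.\]

Let $K$ be a finite set of disjoint arcs joining $R_-$ to $R_+$. Let $M_K$ be their exterior, with a meridional suture on each arc. A diagram for $M_K$ is a diagram for $M$ with an extra basepoint for each $\eta\in K$. If it is admissible for $M$, recording these multiplicities gives a complex over $\F[T_\eta:\eta\in K]$, relatively graded by $H_1(M_K)$. Setting $T=0$ gives $SFH(M_K)$.

The graded homotopy type of this complex depends only on $(M,K)$, compatibly with the $\Phi_Q$. This is the usual invariance theorem with a variable for each suture \cite[Theorem 1.1]{AE15}.

Removing a ball with one suture tensors the complex with $\F^2$. It is realized by adding two small circles, meeting twice, in the region of any chosen suture.

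\subsection{Contact handles}\label{sec:handles}

We use the description by Juh\'asz and Zemke \cite[Section 1.1]{JZ20} of the gluing map of Honda, Kazez and Mati\'c \cite{HKM08}. A contact 1-handle adds a band to the Heegaard surface and does not change the complex.

A contact 2-handle adds a band and two curves. These follow the two halves of the attaching circle, and cross at one point $c$ of the band. Two opposite corners at $c$ meet the boundary, and an effective domain starting at a state containing $c$ vanishes near $c$. Hence $x\mapsto x\cup\{c\}$ is an inclusion of complexes that preserves all multiplicities.

The composite of these maps takes contact classes to contact classes. A convex submanifold of the standard contact $S^3$ has nonzero contact class \cite{HKM08}.

\section{Heegaard diagrams from Markov partitions}\label{sec:markov}

\subsection{Markov partitions}

Let $\widehat Y$ be the compact space whose points are the points of $Y$ together with a choice of side for each leaf of $\cC$ through the point. On $\cC$ itself we choose a quadrant. The flow lifts to $\widehat Y$. Its primitive closed orbits are the interior primitive orbits of $\phi^\sharp$, together with one orbit for each quadrant. We identify the latter with the sutures.

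A rectangle in $\cO$ is \emph{good} if its sides lie on prongs and it contains no cusp except possibly at corners. A \emph{block} is the image of a continuous section of $\widetilde Y\to\cO$ over a good rectangle. Embeddedness and disjointness of blocks are understood in $\widehat Y$.

The \emph{stable wall} of a block is the forward orbit of its vertical sides. The \emph{unstable wall} is the backward orbit of its horizontal sides. A wall converges to $\cC$ along prongs, so it meets the interior of any block in finitely many segments.

A \emph{Markov partition} is a finite family of disjoint embedded blocks that meets every orbit of $\widehat Y$, and whose walls miss the interiors of all the blocks. The flow segments between consecutive returns form \emph{boxes}. Each box joins a full vertical strip of a block to a full horizontal strip of a block. Let $G$ be the directed graph whose vertices are the blocks and whose edges are the boxes. Its primitive loops correspond bijectively to the primitive closed orbits of $\widehat Y$.

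A \emph{connection} is the orbit through a crossing of two prongs. We regard it as an arc in $M$, from the boundary orbit of its horizontal prong to that of its vertical prong. A Markov partition determines the finite set $K$ of connections that run along corners of boxes.

The existence of Markov partitions is classical \cite{Rat73,Bru95}, and \cite{Iak24} gives ones with sides on prescribed leaves. We also need to prescribe one block.

\begin{prop}\label{prop:markov}
Fix finitely many primitive closed orbits of $\widehat Y$.
\begin{enumerate}
\item There is a Markov partition in which these orbits form an embedded multi-loop, and for which $K$ contains any given finite set of connections.
\item Let $R$ be a good rectangle such that any two of its translates with overlapping interiors are related by $\prec$. Then there is a Markov partition with a block $B_0$ over $R$ and the following property. If two distinct points of the given orbits lie in the same block other than $B_0$, then they come from the same lift of $B_0$ and proceed to the same lift of $B_0$.
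\end{enumerate}
\end{prop}

\begin{proof}
In case (1) there is no $B_0$, and the statements about it below are to be ignored.

\emph{The block $B_0$.} For a point of $\widetilde Y$ over $R$, let $\sigma^s$ and $\sigma^u$ be the strong stable and unstable arcs through it that lie over leaves of $R$. Along an orbit, $\int_0^\infty\operatorname{length}(\phi_t\sigma^s)\,dt$ decreases from $\infty$ to $0$, while $\int_{-\infty}^0\operatorname{length}(\phi_t\sigma^u)\,dt$ increases from $0$ to $\infty$. Let $B_0$ be the section on which the two agree. Orbits meet taller and thinner lifts of $B_0$ later. Hence $B_0$ is embedded, and its walls miss its interior.

\emph{The other blocks.} Add blocks $B_1,\dots,B_n$ to obtain a disjoint family meeting every orbit. Cut them so that the walls of $B_0$ miss their interiors. If a vertical leaf of $B_i$ now flows into the interior of a lift of $B_0$, then the whole leaf flows into that lift.

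Suppose a vertical side of $B_i$ does so. Take the first such lift, and delete from $B_i$ the vertical strip that flows into it. If anything is left, the new side flows onto a vertical side of this lift. It enters no earlier lift, since an earlier lift is wider and would have been entered by the old side.

Treat all sides in this way, reversing time for the horizontal ones. The blocks still meet every orbit, and now no wall meets the interior of $B_0$.

\emph{Subdivision.} Fix a large integer $\ell$. For a point of $B_i$ with $i\ge1$, record the next $\ell$ and the previous $\ell$ lifted blocks on its orbit, stopping early in either direction at $B_0$. The level sets of this record are finite unions of good rectangles. Call their components \emph{cells}, and count $B_0$ as a cell too.

A vertical segment of a prong flows towards a cusp, where its two sides meet different lifted blocks. So, once $\ell$ is large,
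\begin{itemize}
\item[($*$)] a given vertical prong segment misses the interior of every cell in $B_1\cup\dots\cup B_n$ whose future record does not stop at $B_0$.
\end{itemize}
The same holds for horizontal segments and past records.

Apply ($*$) to the finitely many full leaves of the $B_i$ that meet walls. A cell whose future record does stop flows into $B_0$, so its interior misses the stable walls as well. The same goes for past records and unstable walls. Thus the walls of the $B_i$ miss the interiors of all cells.

Suppose a cell has a reflex corner, at which, say, the future record changes. The horizontal edge at this corner flows onto a horizontal side of a block, so it lies in an unstable wall. Its prolongation enters the cell, so by ($*$) the past record stops. The corner then flows back into the interior of $B_0$, which is impossible for a point of a wall. Hence the cells are rectangles.

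Finally, consider a point on a vertical side of a cell. Either it lies in a stable wall of some $B_i$, or it reaches a vertical side of some $B_i$ within the recorded future. In the second case, the future record changes across its leaf at every block it meets on the way. In both cases its forward orbit misses the interiors of all cells. Horizontal sides are similar, so the cells form a Markov partition.

By ($*$), any given connection passes through a corner of a cell when $\ell$ is large and there is no $B_0$. Two distinct periodic points in a block are separated by both a vertical and a horizontal prong, so ($*$) also gives the remaining assertions.
\end{proof}

We say that a statement holds for \emph{fine} partitions if there are finite sets of connections and closed orbits such that it holds for every partition as in part (1). The sutures are always included among the orbits.

\subsection{The diagram}

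\begin{prop}\label{prop:diagram}
A Markov partition determines a diagram $\cH$ for $(M,K)$, with curves $\alpha_i,\beta_i$ for each block $i$, having the following properties.
\begin{enumerate}
\item The intersection points are one point $o_i\in\alpha_i\cap\beta_i$ for each block, and one point of $\beta_i\cap\alpha_j$ for each box from $i$ to $j$. Thus the states are the embedded multi-loops of $G$, and $o=\{o_i\}$ is the empty one.
\item The manifold $M_K$ deformation retracts onto $G$, and the grading of a state relative to $o$ is its cycle in $H_1(G)$.
\item The regions are disks, one for each $\eta\in K$ and one, denoted $D_Q$, for each suture. The four regions at an intersection point are those of the four corners of its block or box.
\item The region of a connection has four more corners at boxes than at blocks. The region $D_Q$ has equally many of each.
\end{enumerate}
\end{prop}

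\begin{proof}
Thicken the blocks slightly along the flow, and cut $Y$ along the walls. The result consists of the thickened blocks and the boxes, glued only along tops and bottoms. It retracts onto $G$.

In each half-leaf of $\cC$, the walls form a collar of $\cC$. Collapse these collars towards $\cC$ along the flow, keeping the orbits along which a stable wall meets an unstable one. This identifies the cut manifold with $M_K$, without disturbing the interior closed orbits. The stable and unstable walls become the two halves of $\partial M_K$, and the corner lines between them become the sutures.

Give each piece coordinates $(u,s,t)\in[-1,1]^3$, with $u$ horizontal, $s$ vertical and $t$ along the flow. Consider the vector fields
\[\partial_t+u\partial_u-s\partial_s\ \text{ on boxes},\qquad (t^2-\tfrac14)\partial_t+u\partial_u-s\partial_s\ \text{ on blocks},\]
interpolated where the pieces meet. The resulting field enters along the unstable walls and exits along the stable ones. No trajectory crosses a block from bottom to top, so its negative is gradient-like. Each block contains one critical point of index one and one of index two. The connecting trajectories are the central segment of each block and the core of each box. This gives (1) and (2).

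The entrance surface is a union of bands, and the two-dimensional stable manifolds meet it along their cores. Hence the trajectories running from boundary to boundary sweep out collars of the sutures. This gives (3).

The suture around a connection consists of four corner lines, one in each of its quadrants. Each starts at the top of a block and ends at the bottom of a block, so it passes one more box than it does blocks. The suture $Q$ is a single closed corner line. This gives (4).
\end{proof}

\subsection{Domains and their index}

An \emph{orbit sum} is an integer combination of primitive closed orbits of $\widehat Y$. We write $[x]\in H_1(G)$ for the cycle of an orbit sum $x$. States are orbit sums with coefficients $0$ and $1$.

A \emph{class from $x$ to $y$} is a class $Z\in H_2(M,L)$ with boundary $y-x$, where $L$ is the union of the sutures and the orbits involved. It has an intersection number $Z(\eta)$ with each connection. We call $Z$ \emph{positive} if $Z(\eta)\ge0$ for every connection $\eta$.

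For an interior primitive orbit $c$, let $w_Z(c)$ be half the intersection number of $Z$ with the curves in which the local stable leaf of $c$ meets $\partial\nu(c)$. Set $w_Z=0$ on the sutures, and extend linearly.

Consider a closed path that runs alternately in unstable and stable leaves of $\cC$. Flow its unstable arcs backward and its stable arcs forward. This shows that
\begin{equation}\label{eq:path}
Z\cdot(\text{path})=\sum\pm Z(\eta),
\end{equation}
where $\eta$ runs over the corners of the path, with a plus sign where it passes from an unstable leaf to a stable one.

Apply this to the boundary of a good rectangle $R$. By the symmetry of linking numbers,
\begin{equation}\label{eq:corner}
Z(NE)+Z(SW)-Z(NW)-Z(SE)=x(R)-y(R).
\end{equation}
Here $x(R)$ counts the lifts of $x$ in $R$ with multiplicity. At a corner that is a cusp, we set $Z=0$ and count the suture of that quadrant as lying in $R$.

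The manifold $M$ is obtained from $M_K$ by attaching one 2-handle for each $\eta\in K$. Let $b:\Z^K\to H_1(G)$ be the boundary map. Since $H_2(M_K)=0$, restriction to $K$ is a bijection
\begin{equation}\label{eq:dict}
\{\text{classes from }x\text{ to }y\}\longleftrightarrow\{D\in\Z^K: bD=[y]-[x]\}.
\end{equation}
The coefficient of this equation at a box is \eqref{eq:corner}, which is the corner condition for a domain. So the domains from a state $x$ to a state $y$ with multiplicities $n_Q$ at the sutures correspond to the classes from $x-\sum\epsilon_Qn_QQ$ to $y$.

\begin{lemma}\label{lem:index}
Suppose that $x$, $y$ and the sutures together form an embedded multi-loop. If a domain $D$ from $x$ to $y$ corresponds to $Z$, then
\[\mu(D)=\sum_Q n_Q+w_Z(x)+w_Z(y).\]
\end{lemma}

\begin{proof}
By Proposition \ref{prop:diagram}(4), $e(D)=\sum n_Q-2n_o(D)$. It is therefore enough to show the following for each loop $c$ of $x$ or $y$: the average multiplicities at the boxes of $c$, minus those at its blocks, add up to $w_Z(c)$. The regions $D_Q$ contribute nothing to this difference.

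Suppose $c$ is interior. Follow one quadrant of $c$, going horizontally from the corner of each block to the corner of the next box, and then vertically to the corner of the next block. This path closes up after one or two turns. It is parallel to the curves defining $w_Z(c)$, because no other orbit of $x\cup y$ enters these blocks. Now average \eqref{eq:path} over the four quadrants.

Suppose $c$ is a suture. At the three corners on its own prongs the terms cancel. At the fourth corner the path is parallel to a boundary orbit, which has intersection number zero with $Z$.
\end{proof}

\section{Positive classes and Fried pants}\label{sec:positive}

\subsection{Finiteness}

Fix a Markov partition whose set $K_0$ contains all the connections at corners of edge rectangles for $\cC$. Let $G_0$ be its graph. All fine partitions will satisfy $K\supset K_0$.

\begin{lemma}\label{lem:finite}
A class from $0$ to a nonnegative orbit sum, or from a nonnegative orbit sum to $0$, vanishes if it is nonnegative on $K_0$.

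Consequently the diagrams of fine partitions are admissible. Moreover, for each orbit sum $x$, only finitely many classes from $x$ to a nonnegative orbit sum are nonnegative on $K_0$.
\end{lemma}

\begin{proof}
Let $Z$ go from $0$ to $y\ge0$; the other case is its mirror image. Apply \eqref{eq:corner} to a blue edge rectangle. It shows that $Z$ vanishes at the corners of this rectangle, and that $y$ misses it.

Now take the staircase of a red quadrant, with coordinates $p=(0,0)$ and $v_i=(u_i,s_i)$. Let $R_i=[u_{i-1},u_i]\times[0,s_i]$. Its northeast corner is a cusp, and its northwest corner is a corner of a blue edge rectangle. Hence
\[Z(u_{i-1},0)-Z(u_i,0)=-y(R_i).\]
Summing over a period shows that $y$ misses every $R_i$. Every interior orbit and every suture meets a blue edge rectangle or one of the $R_i$, so $y=0$.

Formula \eqref{eq:corner} now shows that $Z$ vanishes at the corners of red edge rectangles too. Thus $Z\in H_2(M)$ has intersection number zero with every edge of the triangulation. The edges generate $H_1(M,\partial M)$, so $Z=0$.

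By \eqref{eq:dict}, the rational polyhedron $\{D\ge0:[x]+bD\ge0\}\subset\mathbb R^{K_0}$ therefore contains no ray, and so is bounded. Each cycle of $G_0$ comes from finitely many nonnegative orbit sums. This gives the last assertion.
\end{proof}

Fix $x$. Each of these finitely many classes is either positive or negative on some connection. So, for a fine partition, every effective domain starting at $x$ with $\sum n_Q$ below a given bound corresponds to a positive class, and Lemma \ref{lem:index} applies to it.

\subsection{Carried surfaces}

For a boundary orbit $\pi$, let $A_\pi\subset\partial M$ be the annulus between the two adjacent sutures. Orient it to meet positively the connections with an endpoint on $\pi$.

Call an end of a carried surface \emph{flat} if it is a flat vertex in every face that meets it. A flat end runs through one whole staircase. The boundary orientation turns clockwise about the vertex, so the end runs against the flow if its quadrant is red and with the flow if it is blue. By \eqref{eq:corner}, the two boundary components of $A_\pi$ follow the opposite rule.

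The next lemma is a relative form of the duality between carried classes and directed dual cycles in \cite{LMT24}.

\begin{lemma}\label{lem:carried}
Let $Z$ be a positive class, and let $\mathcal L$ be a finite set of interior primitive orbits containing those in $\partial Z$. Then
\[Z=[F]+\sum_\pi m_\pi A_\pi,\qquad m_\pi\ge0,\]
where $F$ is carried by the veering triangulation for $\cC\cup\mathcal L$ and its ends on $\partial M$ are flat. Moreover $w_Z\ge0$, and $-\chi(F)=\sum_{c\in\mathcal L}w_Z(c)$ is half the number of faces of $F$.
\end{lemma}

\begin{proof}
Fix a chain representing $Z$. Let $t$ be a tetrahedron, and let $\pi$ be a prong of $\cC$ that crosses the interior of $R_t$. Follow $\pi$ from $\partial M$ into $R_t$, and continue within $R_t$ to the center of $t$. Let $h(\pi,t)$ be the intersection number of the chain with this path.

If $\pi$ is horizontal and $\pi'$ is vertical, they cross in $R_t$ at a connection $\eta$, and
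\[h(\pi,t)-h(\pi',t)=Z(\eta)\ge0 .\]
So $h(\cdot,t)$ has a minimum over the horizontal prongs. Add a multiple of $\partial t$ to the chain, for each $t$, to make this minimum zero. Then $h(\pi',t)\le0$ for every vertical $\pi'$.

Let $f$ be a face from $t$ up to $t'$, and let $\psi(f)$ be the intersection number of the chain with its dual edge. Every horizontal prong crossing $R_t$ crosses $R_{t'}$, with $h(\pi,t')=h(\pi,t)+\psi(f)$. Choosing $\pi$ with $h(\pi,t)=0$ gives $\psi(f)\ge0$. Thus the cocycle $\psi$ is the weight system of a carried surface $F$.

The sum of $\psi$ along the dual cycle of a vertical or horizontal half-leaf is the intersection number of $Z$ with the corresponding boundary curve. For $\cC$ this number is zero, so the ends of $F$ on $\partial M$ are flat. The vertical cycles of $c\in\mathcal L$ give $2w_Z(c)$. Each face lies on exactly one vertical cycle, which proves the formula for $\chi(F)$. Since $\mathcal L$ may be enlarged, $w_Z\ge0$ on every orbit.

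Finally, $Z-[F]$ is supported in $\partial M$. Take a tetrahedron $t$ that $\pi$ enters from its cusp. The coefficient of $A_\pi$ is $h(\pi,t)$ if $\pi$ is horizontal and $-h(\pi,t)$ if it is vertical. Both are nonnegative.
\end{proof}

Consider a domain from $x$ to $y$ to which both lemmas apply, and let $\mathcal L$ be the interior part of $x\cup y$. Writing $k_Q$ for the number of ends of $F$ in $Q$, we have
\begin{align}
\mu&=\textstyle\sum_Q n_Q-\chi(F)+w_Z(x\cap y),\label{eq:index}\\
\epsilon_Q(x_Q-y_Q)&=n_Q+k_Q-\textstyle\sum_{\pi\subset\partial Q}m_\pi.\label{eq:flip}
\end{align}

\subsection{Surfaces with two faces}

\begin{lemma}\label{lem:two}
Let $\gamma,\gamma'$ be simple interior multi-orbits, and let $F$ be a surface with two faces carried by the triangulation for $\cC\cup\gamma\cup\gamma'$. Suppose that the interior part of $\partial F$ is $\gamma'-\gamma$, and that any ends of $F$ on $\cC$ or on $\gamma\cap\gamma'$ are flat. Then $F$ is an embedded Fried pants.

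Conversely, every embedded Fried pants is such a surface. Its three ends do not all have the same direction relative to the flow. Their valences are either $(1,1,4)$, with two flat ends in distinct quadrants of the same color, or $(2,2,2)$, with one flat end.
\end{lemma}

\begin{proof}
The surface $F$ is a once-punctured torus, or a thrice-punctured sphere with valences $(1,1,4)$ or $(2,2,2)$. Its class is positive, by transversality. It is also nonzero, because $w_{[F]}\ne0$. By Lemma \ref{lem:finite} it has ends in both directions. This excludes the torus.

Each end crosses equally many vertical and horizontal half-leaves, and the two faces provide two crossings of each kind. So for valences $(1,1,4)$ the univalent ends are flat, and for $(2,2,2)$ exactly one end is flat.

In the first case the two faces share the edge opposite their flat vertices, so the flat quadrants have the same color. If these quadrants were equal, a deck transformation would exchange the two lifted faces and preserve this edge, which is impossible.

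Flat ends therefore all have the same direction. Ends on a common orbit are parallel, and if they are not flat they have the same orientation, since they cross the half-leaves positively. So no cancellation occurs in $\partial F$. Hence there is no end on $\gamma\cap\gamma'$, and exactly one end, of multiplicity $\pm1$, on each other orbit of $\gamma\cup\gamma'$.

For the converse, note that an end parallel to the boundary orbits is flat, because all its crossings with them would be positive.
\end{proof}

\subsection{The basepoint actions}

For a simple interior multi-orbit $\gamma$, let $W_\gamma$ be the span of the states with interior part $\gamma$. Let $\Omega_\gamma$ be the state consisting of $\gamma$ and all the red sutures.

If $Z$ is the class of an embedded Fried pants, let $\Phi_Z$ be the product of the $\Phi_Q$ over its ends on $\partial M$. There are at most two factors, and they commute.

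\begin{prop}\label{prop:form}
Fix $\gamma$ and an integer $r\ge2$. The following hold for fine partitions.
\begin{enumerate}
\item On $W_\gamma$ we have $\partial_n=0$ whenever $2\le\sum n_Q\le r$. The $\Phi_Q$ preserve $W_\gamma$, commute with $\partial_0$, and make $W_\gamma$ a free $\Cl$-module generated by $\Omega_\gamma$.
\item The effective index one domains that start at $\Omega_\gamma$ and avoid the sutures are exactly the classes $Z$ of embedded Fried pants from $\gamma$. If $c(Z)$ is the count of holomorphic disks, and $\gamma_Z$ is the target of the pants, then
\[\partial_0\Omega_\gamma=\sum_Zc(Z)\,\Phi_Z\,\Omega_{\gamma_Z}.\]
\end{enumerate}
\end{prop}

\begin{proof}
The vanishing of $\partial_n$ follows from \eqref{eq:index}. We may assume that it also holds on the finitely many states reached from $W_\gamma$ by $\partial_0$. Then \eqref{eq:curv} gives the Clifford relations, and commutation with $\partial_0$, at chain level.

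By \eqref{eq:index}, a domain counted by $\Phi_Q$ has $F=\varnothing$, so it preserves $\gamma$. Call a suture \emph{flipped} in a state if its coefficient differs from its coefficient in $\Omega_\gamma$. The polygon $D_Q$ counts once, and flips $Q$ if it was not flipped. By \eqref{eq:flip}, every other domain counted by $\Phi_Q$ lowers the number of flipped sutures. Hence the ordered monomials in the $\Phi_Q$, applied to $\Omega_\gamma$, form a basis of $W_\gamma$. This proves (1).

Each $A_\pi$ meets one suture of each color. So if the sutures in a monomial all have the same color, \eqref{eq:flip} rules out the lower terms. Such a monomial takes $\Omega_\gamma$ to the state in which exactly those sutures are flipped.

Now take a domain as in (2). By \eqref{eq:index}, $F$ has two faces and $w_Z(x\cap y)=0$. By Lemma \ref{lem:two} it is an embedded Fried pants. The left side of \eqref{eq:flip} is nonnegative for $x=\Omega_\gamma$, and $k_Q=0$ for all quadrants of one color. Therefore every $m_\pi$ is zero. So $Z=[F]$, and the final state is $\Phi_Z\Omega_{\gamma_Z}$.

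Conversely, the class of an embedded Fried pants is positive and has index one.
\end{proof}

\section{Computation of the differential}\label{sec:count}

\begin{thm}\label{thm:count}
Let $Z$ be the class of an embedded Fried pants from $\gamma$ to $\gamma'$. For fine partitions, $c(Z)$ is the number modulo two of embedded Fried pants from $\gamma$ to $\gamma'$ in the class $Z$.
\end{thm}

Write $x=\Omega_\gamma$, and let $y$ be the final state. We argue, for all $\cC$ at once, by induction on the number of flat ends in the interior of $M$. This number depends only on $Z$, because these are the interior ends at which $w_Z=0$.

\subsection{Flat ends on the boundary}

Suppose that $Z=[F]$ and that all flat ends of $F$ lie on $\partial M$. The faces of $F$ are those in the staircases of these ends. So $F$ is the only pants in its class, and we must show that $c(Z)=1$.

\begin{lemma}\label{lem:hull}
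There are a good rectangle $R$ and elements $g_1,g_2\in\pi_1(Y)$ with the following properties.
\begin{enumerate}
\item The elements $g_1$, $g_2$ and $g_1g_2$ represent the three ends of $F$, each traversed once forward. The first two belong to one of the states $x,y$, and the third to the other.
\item The only lifts of $x\cup y\cup\cC$ in $R$ are four points, fixed by $g_1$, $g_2$, $g_1g_2$ and $g_2g_1$.
\item The rectangle $R$ contains rectangles of both faces of $F$.
\item Any two translates of $R$ with overlapping interiors are related by $\prec$.
\end{enumerate}
\end{lemma}

\begin{proof}
Reflecting the picture exchanges the roles of $x$ and $y$, so we may draw a flat vertex $p$ with its staircase $pv_iv_{i+1}$ to the northeast. Let $A$ be the forward generator of the stabilizer of this quadrant. In the lift of $F$, let $q_i$ be the flat vertex of the face on the other side of $v_iv_{i+1}$. Call $v_i$ \emph{opposite} if its end has the direction opposite to the end at $p$. By Lemma \ref{lem:two} we may assume that $v_0$ is opposite.

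\emph{The group elements.} For valences $(1,1,4)$ we have $Av_i=v_{i-1}$. The forward generator $B$ for the quadrant at $q_0$ satisfies $Bv_0=v_1$. The three ends, coherently oriented, are represented by $A$, $B$ and $(AB)^{-1}$. So $AB$ is the forward generator at $v_0$. Put $(g_1,g_2)=(A,B)$ and $C=AB$.

For valences $(2,2,2)$ we have $Av_i=v_{i-2}$. The stabilizer of $v_i$ is generated by an element $S_i$ with $S_iv_{i+1}=v_{i-1}$, and $A=S_0S_1$. So $S_i$ is forward exactly when $v_i$ is opposite. Put $C=S_0^2$. Let $(g_1,g_2)=(S_0,S_1)$ if $v_1$ is opposite, and $(g_1,g_2)=(A,S_1^{-1})$ otherwise.

This gives (1). Let $j\in\{1,2\}$ be the least positive index for which $v_j$ is opposite.

\emph{The rectangle.} Let $v'$ be the neighbor of $v_0$, other than $v_1$, in the staircase of $q_0$. In all cases $C$ is forward, fixes $v_0$, and takes $v'$ to $v_{-1}$. So $v_{-1}$ lies horizontally between $v'$ and $v_0$. It is not in the rectangle of the face $q_0v'v_0$, so it is higher than $q_0$.

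The symmetric argument at $v_j$ shows that $v_{j+1}$ lies to the right of $q_{j-1}$. If $j=2$, then $S_1^{-2}$ is forward, so $q_1=S_1^{-2}q_0$ lies above and to the left of $q_0$.

It follows that the rectangles of the faces
\[pv_iv_{i+1}\quad(-1\le i\le j),\qquad q_iv_iv_{i+1}\quad(0\le i<j)\]
cover a good rectangle $R$ with southwest corner $p$, with top side on a prong of $q_0$, and with right side on a prong of $q_{j-1}$. The lifts of $x\cup y\cup\cC$ in $R$ are $p,v_0,v_1$, together with $q_0$ if $j=1$ or $v_2$ if $j=2$. This gives (2) and (3).

\emph{The translates.} A connection $\eta$ in the interior of $R$ lies in the interior of a face rectangle of $F$. Apply \eqref{eq:corner} to the rectangle spanned by $\eta$ and the flat vertex of this face. Its right side is $1$, so $Z(\eta)\ge1$.

We claim that $Z$ vanishes at the corners of $R$. The connection at the northwest corner runs from $q_0$ to $p$. It can be moved across the orbit $v_0$ to an arc in $F$ joining these flat ends, with its first endpoint pushed above $F$ to the horizontal prong and its last endpoint pushed below $F$ to the vertical prong. That arc has intersection number $-1$ with $F$, and crossing $v_0$ changes the number by $\pm1$. Since $Z$ is positive, $Z(NW)=0$. In the same way $Z(SE)=0$. Then \eqref{eq:corner} gives $Z(NE)=0$.

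So no corner of a translate of $R$ lies in the interior of another translate. Suppose that $R$ and $gR$ overlap and are not related by $\prec$. Then their vertical sides, or their horizontal sides, lie on the same two prongs. Hence $g^2$ fixes both $p$ and an adjacent corner of $R$. These lie on one leaf, so $g^2=1$, and thus $g=1$. This proves (4).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count} in the base case]
Apply Proposition \ref{prop:markov}(2) to $R$ and the orbits of $x\cup y$. Let $G_F$ and $K_F$ be the resulting graph and set of connections.

The orbits of $g_1$ and $g_2$ give embedded loops of $G_F$ that meet only at $B_0$. Their concatenation is the loop of $g_1g_2$. The orbits of $x\cap y$ form an embedded multi-loop disjoint from both. So $x$ and $y$ have the same cycle $z\in H_1(G_F)$, and no other nonnegative orbit sum has this cycle.

The cycle $z$ is not embedded, so the diagram of this partition has no state in grading $z$. Therefore
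\[SFH(M_{K_F},z)=0 .\]

Now take a fine partition with $K\supset K_F$, and puncture its diagram only at $K_F$. This is another diagram for $M_{K_F}$. The gradings of the two diagrams agree. Indeed, in each of them the homology is supported on nonnegative cycles and is nonzero at $0$, where $o$ is the only state.

The states in grading $z$ are now $x$ and $y$. The connections in $K_F$ miss the interior of $B_0$, so they miss $F$ by Lemma \ref{lem:hull}(3). By \eqref{eq:dict}, $Z$ is then the only domain from $x$ to $y$ that vanishes on $K_F$. The only such domain from $y$ to $x$ is $-Z$, which is not effective. Since the homology is zero, $c(Z)=1$.
\end{proof}

\subsection{Drilling a flat end}

Suppose that a pants in the class $Z$ has a flat end on an interior orbit $\delta$. This end runs once around $\delta$ within one quadrant, so $M'=M\setminus\nu(\delta)$ has four new sutures. Let $\Cl'$ be their Clifford algebra. By induction, Theorem \ref{thm:count} holds for $\cC\cup\delta$ and the classes that map to $Z$.

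The pants for $\cC\cup\delta$ in these classes are exactly the pants for $\cC$ in the class $Z$. Each has its end on $\delta$ in one of the new quadrants, say $Q(F)$. The color of $Q(F)$ is determined by $Z$. Put
\[\theta=\sum_{[F]=Z}\Phi_{Q(F)}\in\Cl'.\]
We must show that $c(Z)$ is the parity of the number of terms in this sum.

\begin{lemma}\label{lem:indec}
Suppose $Z=Z_1+Z_2$, where $Z_1$ and $Z_2$ are positive classes from $x$ to $z$ and from $z$ to $y$, and $z$ is nonnegative away from $\delta$. Then $Z_1=0$ or $Z_2=0$.
\end{lemma}

\begin{proof}
Write $w_i=w_{Z_i}$. These are nonnegative and add up to $w_Z$, so $w_i(\delta)=0$. The symmetry of linking numbers gives $w_1(y-z)=w_2(z-x)$. Hence
\[w_1(x+z)+w_2(z+y)=w_Z(x+y)=1 .\]
The two terms on the left are at least $-\chi(F_1)$ and $-\chi(F_2)$, where $F_i$ is given by Lemma \ref{lem:carried}. So one $F_i$ is empty, and that $Z_i$ is a nonnegative sum of annuli. The proof of Proposition \ref{prop:form}(2) shows that a decomposition of $Z$ as in Lemma \ref{lem:carried} contains no annuli. So this $Z_i$ is zero.
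\end{proof}

\begin{proof}[Proof of the inductive step]
Fix a fine partition for $\cC$, with graph $G$, connections $K$ and diagram $\cH$.

\emph{Step 1: an invariant that records $c(Z)$.} Take the complex over $\F[T_\eta]$ of $(M,K)$ or of $(M',K)$. Grade it by $H_1(G)$, giving $T^Dz$ the grading $[z]-bD$. Set $T_\eta^{Z(\eta)+1}=0$ for all $\eta$. Consider the gradings $[x]+k[\delta]$ with $|k|\le10$; this range includes all those used below.

For a fine partition, Lemmas \ref{lem:finite} and \ref{lem:indec} show the following. If $0\le D\le Z|_K$ and $[x]+k[\delta]+bD$ is a nonnegative cycle, then $D=0$ or $D=Z|_K$.

So the spectral sequence of the filtration by total degree in $T$ has just one differential after the first page is reached. It is a map
\[d:E_x\to E_y,\]
where $E_x$ and $E_y$ are the homology groups at $T=0$ in the gradings $[x]+\Z[\delta]$ and $[y]+\Z[\delta]$. This map commutes with homogeneous chain maps over $\F[T_\eta]$.

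For $M$, the space $E_x$ is spanned by the two states that agree with $x$ away from $\delta$. We have $dx=c(Z)\,y$, and $d$ kills the other state for reasons of grading.

For $M'$, compute with a fine partition for $\cC\cup\delta$ whose connections include $K$. By Proposition \ref{prop:form}, $E_x$ and $E_y$ are free left $\Cl'$-modules of rank one. By the inductive hypothesis, $d$ is right multiplication by $\theta$. In any other diagram for $(M',K)$, and with any choice of free generators, it is therefore right multiplication by $u\theta u'$ for some units $u,u'$.

\emph{Step 2: the local model.} Let $N$ be the union of the thickened blocks and boxes along $\delta$. It is a solid torus with four longitudinal sutures, and the curves of these blocks form a diagram for it. This diagram has two states, $\varnothing$ and $\delta$, and its four regions are polygons. Write $\Phi^{\mathrm{out}}_Q$ for the basepoint actions of $\partial N$. Both red ones send $\delta$ to $\varnothing$, and both blue ones send $\varnothing$ to $\delta$.

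Cut each block along $\delta$ into four, along the leaves of $\delta$. This gives a Markov partition for $\cC\cup\delta$. Call its diagram $\cH'$. The curves of the new blocks form a diagram for $N'=N\setminus\nu(\delta)$. It has sixteen states, namely the subsets of the new sutures. Its regions are four inner polygons, four outer polygons, and the four annuli $A_\pi$.

By Lipshitz's formula, the index of a domain in this local diagram is its total multiplicity on the polygons. So the differential vanishes, and the proof of Proposition \ref{prop:form}(1) applies to both the inner and the outer actions. It gives $SFH(N')=\Cl'\,\Omega$ and $\Phi^{\mathrm{out}}_Q\Omega=\Phi_Q\Omega$, where $\Omega$ consists of the red sutures. The inner and outer actions commute by \eqref{eq:curv}. Hence $SFH(N')\cong\Cl'$, with $\Phi^{\mathrm{out}}_Q$ acting by \emph{right} multiplication by $\Phi_Q$.

Identify $-N$ with a neighborhood of a Legendrian unknot in the standard $S^3$, whose boundary is convex with four dividing curves. Identify $-N'$ with an invariant collar of this boundary. Attaching contact 1- and 2-handles to the inner boundary of $N'$ produces $N''$, the complement of some standard balls in $N$. The resulting map
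\[\Psi:SFH(N')\to SFH(N'')\]
is nonzero, because it hits a nonzero contact class. By Section \ref{sec:handles}, it is homogeneous and commutes with the outer actions.

The group $SFH(N'')$ is a sum of copies of $SFH(N)$. On it the two red outer actions agree, as one sees by placing the small circles for the balls in a blue region. Likewise the two blue ones agree.

Thus $J=\operatorname{im}\Psi$ is a nonzero right $\Cl'$-module on which generators of the same color act equally. A red and a blue generator have anticommutator $1$, so both act nontrivially. We conclude:
\begin{enumerate}
\item[(a)] $J$ is nonzero in both gradings in which $SFH(N'')$ is supported;
\item[(b)] $\theta$ acts nontrivially on $J$ if and only if it has an odd number of terms.
\end{enumerate}

\emph{Step 3: comparison.} Attach the same handles to $\cH'$. The new curves lie in the local diagram. Each stays in the components of the complement of the curves of its own type that meet the inner boundary, so it misses the other curves of that type. We obtain a diagram $\cH''$ for $(M\setminus\text{balls},K)$, and an inclusion of the complex of $\cH'$ into that of $\cH''$ over $\F[T_\eta]$.

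Both diagrams are admissible. An effective periodic domain of $\cH''$ vanishes near the points $c$ of Section \ref{sec:handles}, so it comes from $\cH'$. One of $\cH'$ maps to zero in $H_2(M)$ by Lemma \ref{lem:finite}. It is then a multiple of $\partial\nu(\delta)$, which has multiplicities of both signs.

In each diagram, take an edge of $G$ that is not on $\delta$. Its coefficient in the grading of a state is the number of points of the state lying over that edge. As in the base case, this matches the gradings with those of Step 1 modulo $[\delta]$.

It also shows that the states in the gradings $[x]+\Z[\delta]$ consist of a fixed outside part and an arbitrary local state. A domain between two of them that avoids $K$ and the old sutures lies in the local diagram. The same holds for $y$.

So $E_x$ and $E_y$ are both $SFH(N')$ for $\cH'$, and both $SFH(N'')$ for $\cH''$. The inclusion induces $\Psi$ on each. Writing $d'$ and $d''$ for the maps of Step 1 in these two diagrams, we get
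\[d''\circ\Psi=\Psi\circ d' .\]

Up to graded isomorphism, $d''$ is a sum of copies of the map $d$ for $M$. So by (a), the left side is nonzero if and only if $c(Z)=1$. The right side sends $\omega$ to $\Psi(\omega)\,u\theta u'$. By (b), it is nonzero if and only if $\theta$ has an odd number of terms.
\end{proof}

\section{Identification of the complexes}\label{sec:proofs}

\subsection{Boundary orbits}

Let $V$ be the vector space spanned by the boundary orbits. Then $PC(\phi,\cC)=\bigoplus_\gamma\Lambda^*V\otimes\gamma$, where $\gamma$ runs over the simple interior multi-orbits.

Let $\Cl$ act on $\Lambda^*V$ on the right, with $\Phi_Q$ acting by $\iota_Q$ for red $Q$ and by $\lambda_Q$ for blue $Q$. The Clifford relations hold. Let $\Omega$ be the product of the orbits of the vertical prongs. Apply to $\Omega$ any set of red generators followed by any set of blue ones. The resulting elements form a basis, by triangularity with respect to the number of horizontal prongs. So $\Lambda^*V$ is free on $\Omega$.

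An end in a red quadrant deletes an adjacent boundary orbit, and an end in a blue quadrant adds one. Therefore
\begin{equation}\label{eq:PC}
PC(\phi,\cC)\cong\bigoplus_\gamma\Cl\otimes\gamma,\qquad
\partial(\omega\otimes\gamma)=\sum_{F:\gamma\to\gamma'}\omega\,\Phi_{[F]}\otimes\gamma' .
\end{equation}
The sum is finite by Lemma \ref{lem:finite}.

Let $Q^+$ be the quadrant that follows $Q$ counterclockwise. Left multiplication by $\Phi_Q$ corresponds to $\iota_{Q^+}$ if $Q$ is red, and to $\lambda_{Q^+}$ if $Q$ is blue. Indeed, these operators commute with the right action and have the required value on $\Omega$.

\subsection{Passing to the limit}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Order the nonnegative cycles of $G_0$ by declaring $z+bD\le z$ for $D\ge0$. By Lemma \ref{lem:finite} this is a partial order, and only finitely many cycles lie below a given one.

Let $\cD$ be a finite downward closed set that contains all the embedded cycles. For a fine partition, the states whose cycles lie in $\cD$ span a subcomplex $CF_\cD$ of $CF(\cH)$. They are all the orbit sums with coefficients $0,1$ and cycle in $\cD$.

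The order filters $CF(\cH)$. The associated graded complex is that of $\cH$ punctured at $K_0$, so it computes $SFH(M_{K_0})$. By Proposition \ref{prop:diagram}, with gradings matched as in Section \ref{sec:count}, this group is supported on the embedded cycles of $G_0$. Hence $CF_\cD\subset CF(\cH)$ is a quasi-isomorphism.

To an ordered monomial $\Phi_{Q_1}\cdots\Phi_{Q_k}\otimes\gamma$ associate the orbit sum obtained from $\Omega_\gamma$ by flipping $Q_1,\dots,Q_k$. Let $PC_\cD$ be spanned by the monomials for which this sum has its cycle in $\cD$.

Consider the map $\omega\otimes\gamma\mapsto\omega\,\Omega_\gamma$. For a fine partition, it is defined and injective on the finitely many summands of \eqref{eq:PC} that meet $PC_\cD$ or its image under $\partial$. It takes each monomial to the associated state, plus states with fewer flips that are obtained from that state by adding annuli. So it takes $PC_\cD$ isomorphically onto $CF_\cD$. By Proposition \ref{prop:form} and Theorem \ref{thm:count}, it takes $\partial$ to $\partial_0$.

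Thus $PC_\cD$ is a chain complex with homology $SFH(M)$. If $\cD\subset\cD'$, a partition that is fine for both shows that $PC_\cD\subset PC_{\cD'}$ is a quasi-isomorphism. These subcomplexes exhaust $PC(\phi,\cC)$, and the theorem follows. The assertion about gradings is Proposition \ref{prop:diagram}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cfl}]
Rename $U_{Q^+}$ as $U_Q$. The differential in the theorem becomes $\partial+\Phi$, where $\Phi=\sum U_Q\Phi_Q$ acts on the left.

Choose an exhaustion $P_0\subset P_1\subset\cdots$ by subcomplexes of the form $PC_\cD$, with $\Phi_QP_j\subset P_{j+1}$. The inclusions are quasi-isomorphisms. So there is a splitting
\[PC(\phi,\cC)=H\oplus X\oplus\partial X,\]
compatible with every $P_j$, in which $H\subset P_0$ represents the homology.

The component of $\partial+\Phi$ from $X[[U]]$ to $\partial X[[U]]$ is invertible. Cancelling it gives a homotopy equivalent curved complex $H[[U]]$ whose differential has no constant term. The terms of this differential of degree at most $r$ involve only $P_r$.

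For a fine partition, $P_r$ includes quasi-isomorphically into $CF(\cH)$. By Proposition \ref{prop:form}(1), the link Floer differential agrees on $P_r$ with $\partial+\Phi$ up to degree $r$. Extend the splitting of $P_r$ to $CF(\cH)$ and cancel in the same way. The result is a model of $CFL(\phi,\cC)$ with no constant term, and it agrees with $H[[U]]$ up to degree $r$.

A finite model with no constant term is unique up to isomorphism. So one fixed such model is isomorphic to $H[[U]]$ up to every degree $r$. The isomorphisms up to degree $r$ form an inverse system of nonempty finite sets. An element of its inverse limit is the required isomorphism.
\end{proof}

\section{Applications}

\begin{proof}[Proof of Corollary \ref{cor:split}]
The differential preserves the span of each equivalence class, and a one-element class has homology $\F$. Apply Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:susp}]
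Simple multi-orbits of total period $n$ are the same as invariant sets of $n$ points, and there are finitely many of them. The empty set spans the lowest nonzero grading, which matches the normalization of \cite{AT25a}. So the first assertion is Theorem \ref{thm:main}.

For $n>3e/2$ the complex is acyclic. Every generator then occurs as the source or the target of a pants. Suppose the generator is a single orbit. By Lemma \ref{lem:two} it is one end of that pants, and the other two ends form a simple multi-orbit of the same total period.
\end{proof}

For $n<2P$ no generator has two components, so there are no pants and the differential vanishes. This recovers the count of periodic orbits in \cite{AT25b}.

\begin{thebibliography}{HKM08}

\bibitem[AE15]{AE15} A. Alishahi and E. Eftekhary, \emph{A refinement of sutured Floer homology}, J. Symplectic Geom. 13 (2015).

\bibitem[AgT24]{AgT24} I. Agol and C. C. Tsang, \emph{Dynamics of veering triangulations: infinitesimal components of their flow graphs and applications}, Algebr. Geom. Topol. 24 (2024).

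\bibitem[AT25a]{AT25a} A. Alfieri and C. C. Tsang, \emph{Heegaard Floer theory and pseudo-Anosov flows I: Generators and categorification of the zeta function}, arXiv:2504.15420.

\bibitem[AT25b]{AT25b} A. Alfieri and C. C. Tsang, \emph{Heegaard Floer theory and pseudo-Anosov flows II: Differential and Fried pants}, arXiv:2506.07163.

\bibitem[BLS17]{BLS17} J. Baldwin, A. Levine and S. Sarkar, \emph{Khovanov homology and knot Floer homology for pointed links}, J. Knot Theory Ramifications 26 (2017).

\bibitem[Bru95]{Bru95} M. Brunella, \emph{Surfaces of section for expansive flows on three-manifolds}, J. Math. Soc. Japan 47 (1995).

\bibitem[Fri83]{Fri83} D. Fried, \emph{Transitive Anosov flows and pseudo-Anosov maps}, Topology 22 (1983).

\bibitem[GS22]{GS22} P. Ghiggini and G. Spano, \emph{Knot Floer homology of fibred knots and Floer homology of surface diffeomorphisms}, preprint (2022).

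\bibitem[HKM08]{HKM08} K. Honda, W. Kazez and G. Mati\'c, \emph{Contact structures, sutured Floer homology and TQFT}, arXiv:0807.2431.

\bibitem[Hut14]{Hut14} M. Hutchings, \emph{Lecture notes on embedded contact homology}, arXiv:1303.5789.

\bibitem[Iak24]{Iak24} I. Iakovoglou, \emph{Markov partitions for non-transitive expansive flows}, arXiv:2406.13666.

\bibitem[Juh06]{Juh06} A. Juh\'asz, \emph{Holomorphic discs and sutured manifolds}, Algebr. Geom. Topol. 6 (2006).

\bibitem[JZ20]{JZ20} A. Juh\'asz and I. Zemke, \emph{Contact handles, duality, and sutured Floer homology}, Geom. Topol. 24 (2020).

\bibitem[Lip06]{Lip06} R. Lipshitz, \emph{A cylindrical reformulation of Heegaard Floer homology}, Geom. Topol. 10 (2006).

\bibitem[LMT23]{LMT23} M. Landry, Y. Minsky and S. Taylor, \emph{Flows, growth rates, and the veering polynomial}, Ergodic Theory Dynam. Systems 43 (2023).

\bibitem[LMT24]{LMT24} M. Landry, Y. Minsky and S. Taylor, \emph{A polynomial invariant for veering triangulations}, J. Eur. Math. Soc. 26 (2024).

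\bibitem[Ni22]{Ni22} Y. Ni, \emph{Knot Floer homology and fixed points}, preprint (2022).

\bibitem[Rat73]{Rat73} M. Ratner, \emph{Markov partitions for Anosov flows on $n$-dimensional manifolds}, Israel J. Math. 15 (1973).

\bibitem[Sha21]{Sha21} M. Shannon, \emph{Hyperbolic models of transitive topological Anosov flows in dimension three}, preprint (2021).

\bibitem[Tsa23]{Tsa23} C. C. Tsang, \emph{Veering triangulations and pseudo-Anosov flows}, Ph.D. thesis, University of California, Berkeley (2023).

\bibitem[Zem17]{Zem17} I. Zemke, \emph{Quasi-stabilization and basepoint moving maps in link Floer homology}, Algebr. Geom. Topol. 17 (2017).

\end{thebibliography}
\end{document}
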